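# Global rigidity of the period maps of smooth hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farb proved that the Jacobian is the only nonconstant holomorphic map $\mathcal M_g\to\mathcal A_g$ for $g\ge3$, and asked whether other period maps are unique in the same sense. We prove this for smooth projective hypersurfaces of every degree and dimension for which the period map is nonconstant. In particular, the intermediate Jacobian is the only nonconstant holomorphic map from the moduli space of cubic threefolds to $\mathcal A_h$ with $h\le5$, and this moduli space has no nontrivial automorphisms. The main step is a classification of the low-dimensional representations of the fundamental group of the discriminant complement.

## 1. Introduction

Fix $n\ge1$ and $d\ge3$. Let $U\subset|\mathcal O_{\mathbb P^{n+1}}(d)|$ be the space of smooth hypersurfaces, $\widetilde U$ the space of their equations, and $\mathcal M=[U/\mathrm{PGL}_{n+2}]$ the moduli orbifold. Put $\Pi=\pi_1(U)$ and $\widetilde\Pi=\pi_1(\widetilde U)$.

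Primitive middle cohomology is a polarized variation of Hodge structure $\mathbb H$ on $U$, with fibre $(H_{\mathbb Z},Q)$ of rank
$$b=\frac{(d-1)^{n+2}+(-1)^n(d-1)}{d}.$$
Let $\mathcal D$ be its period domain, $O=\operatorname{Aut}(H_{\mathbb Z},Q)$, and $\Phi:U\to O\backslash\mathcal D$ the period map. It is nonconstant except for cubic surfaces, $(d,n)=(3,2)$. Maps to such quotients are always orbifold maps, given by equivariant maps from the universal cover.

### The problem and previous results

Farb [F1] proved that for $g\ge3$ and $h\le g$, the Jacobian is the only nonconstant holomorphic map $\mathcal M_g\to\mathcal A_h$. In [F2, §4] he asked for analogues for other period maps, including the intermediate Jacobian of cubic threefolds. For moduli of curves and certain finite covers, his theorem was extended by Serván [Se], Zhong [Z] and Morris [M].

For hypersurfaces, the best previous result is due to Ding, Si and Sun [DSS]. For plane curves, cubic and quartic threefolds, and cubic fivefolds, they show that the period map is the only holomorphic map *in its own homotopy class*. They also show that global rigidity fails for the Kummer period map. For cubic threefolds they leave three problems open:

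- decide whether the intermediate Jacobian is globally rigid;
- classify the homomorphisms $\pi_1^{\rm orb}(\mathcal M)\to\mathrm{Sp}_{10}(\mathbb Z)$;
- decide whether $\operatorname{Aut}(\mathcal M)$ is trivial, as Baldi, Farb, Javanpeykar and Stover [BFJS] proved for cubic surfaces.

We solve all three, the first two in every degree and dimension in the ranges stated below.

### Results

**Theorem A.** *Let $(d,n)\ne(3,2)$.*

1. *Let $\mathbb V$ be a polarized integral variation of Hodge structure on $U$, of any weight and of rank at most $b$, with nonconstant period map. Then $\mathbb V_{\mathbb Q}\cong\mathbb H_{\mathbb Q}$, up to a Tate twist and a character $\Pi\to\{\pm1\}$.*
2. *The map $\Phi$ is the only nonconstant horizontal holomorphic map $U\to O\backslash\mathcal D$.*

By pullback, the same uniqueness holds on $\mathcal M$. Horizontality is automatic in the classical cases. These are quartic surfaces, cubic fourfolds, and the following.

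**Corollary B.** *Consider plane curves of degree $d$, cubic threefolds, cubic fivefolds or quartic threefolds, and let $g=\binom{d-1}2$, $5$, $21$ or $30$ respectively. If $h\le g$ and $\Psi:U\to\mathcal A_h$ is nonconstant and holomorphic, then $h=g$ and $\Psi$ is the (intermediate) Jacobian.*

Put $H_1=H_{\mathbb Z}\otimes\mathbb C$. Carlson and Toledo [CT] studied the representations $H_\zeta$ of $\widetilde\Pi$, for $\zeta^d=1$ and $\zeta\ne1$, on the eigenspaces in the middle cohomology of the cyclic cover $y^d=f(x)$. They have dimension $b-(-1)^n$.

**Theorem C.** *Let $(d,n)\neq(3,1),(3,2)$.*

1. *The irreducible complex representations $V$ of $\widetilde\Pi$ with $1<\dim V\le b+1$ are exactly the $\chi\otimes H_\zeta$, where $\chi$ is a character and $\zeta^d=1$.*
2. *A homomorphism $\Pi\to O$ either has finite cyclic image or, up to a character $\Pi\to\{\pm1\}$, is conjugate to the monodromy of $\mathbb H$ by an automorphism of $H_{\mathbb Z}$ preserving $Q$ up to sign.*

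Say that *generic Torelli* holds if a very general point of $\mathcal M$ is alone in its fibre of $\Phi$. This is known for cubic threefolds [CG], and for all but finitely many $(d,n)$ [D, V2].

**Corollary D.** *If $(d,n)\ne(3,1),(3,2)$ and generic Torelli holds, then the identity is the only nonconstant holomorphic orbifold map $\mathcal M\to\mathcal M$.*

### Method

We use the key idea of [F1]: a classification of small representations determines the monodromy, and the monodromy determines the holomorphic map. For the second step we use Hain's form of the argument [F1, §3].

For the first step Farb could quote Korkmaz [K]. The analogue for hypersurfaces is Theorem C, and its proof occupies most of this paper. The eigenspace argument in Lemma 3.3 is in the spirit of [Fo, FH, K]. Intersecting the images of generators, as in Lemma 4.1, is a device used for braid groups by Sysoeva [Sy].

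## 2. Groups attached to graphs

Put $m=n+1$ and $e=d-1$, and write $b_m$ for $b$ when $d$ is fixed. Then
$$b_m=e\,b_{m-1}-(-1)^me,\qquad e^m-b_m=b_{m-1}\ge2.\tag{1}$$
Let $m_0=4$ if $d=3$, and $m_0=2$ if $d\ge4$. The hypothesis of Theorem C is $m\ge m_0$.

Let $\Gamma=I_e^m$ be the graph on $\{1,\dots,e\}^m$ with an arrow $i\to j$ whenever $j-i$ is a nonzero vector with entries in $\{0,1\}$. We use these conventions.

- Subgraphs are always induced.
- Two vertices are *far* if they are distinct and not adjacent. Vertices of a product are far if their components in one factor are far.
- $A_\ell$ denotes an induced path with $\ell$ vertices, with any orientation.
- Vertices of $I_2^m$ are identified with subsets of $\{1,\dots,m\}$, written as strings such as $134$. Distinct subsets are adjacent when one contains the other.

For a subgraph $\Sigma$, let $G(\Sigma)$ have generators $t_i$ ($i\in\Sigma$) and relations
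$$\begin{aligned}
t_it_j&=t_jt_i&&(i,j\text{ far}),\\
t_it_jt_i&=t_jt_it_j&&(i,j\text{ adjacent}),\\
t_it_jt_kt_i&=t_jt_kt_it_j&&(i\to j\to k,\ i\to k).
\end{aligned}$$
Thus $G(A_\ell)$ is the braid group $B_{\ell+1}$. We use the following part of Lönne's presentation of $\Pi$.

**Theorem (Lönne [L]).** *There is a surjection $G(\Gamma)\to\Pi$ sending each $t_i$ to a meridian of the discriminant.*

Given the braid relations, the third relation is equivalent to
$$t_k\ \text{ commutes with }\ t_it_jt_i^{-1}=t_j^{-1}t_it_j.\tag{2}$$
Condition (2) is invariant under cyclic rotation of $(i,j,k)$.

If $i,j$ are adjacent, conjugation by $t_it_j$ takes $t_i$ to $t_j$ and fixes every generator far from both. We call this *sliding* $i$ to $j$.

Modules are finite-dimensional over $\mathbb C$, and $x_i$ denotes the action of $t_i$. A module is *abelian* if the $x_i$ commute.

**Lemma 2.1.** *Let $\Sigma$ be connected.*

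(a) *All ordered pairs of adjacent generators are conjugate in $G(\Sigma)$.*

(b) *If two adjacent generators commute in a quotient of $G(\Sigma)$, then all generators are equal in that quotient.*

(c) *If $\Sigma$ contains an $A_4$, then the commutator subgroup $G(\Sigma)'$ is perfect. Hence a module whose composition factors are all one-dimensional is abelian.*

*Proof.* (a) For an edge $\{i,j\}$, conjugation by $t_it_jt_i$ swaps $t_i$ and $t_j$. Consider two edges $\{i,j\}$ and $\{j,k\}$. If $i,k$ are far, then $t_it_jt_k$ conjugates $(t_i,t_j)$ to $(t_j,t_k)$. If they are adjacent, then by (2) one of $t_it_kt_i^{-1}$ and $t_kt_it_k^{-1}$ commutes with $t_j$. This element conjugates one of $t_i,t_k$ to the other. Now use connectedness.

(b) Commuting elements that satisfy the braid relation are equal. Apply (a).

(c) The group $B_5'$ is perfect [GL], so $B_5$ has abelian image in $G(\Sigma)/G(\Sigma)''$. By (b) this quotient is abelian. A module with one-dimensional composition factors has solvable image, so the perfect group $G(\Sigma)'$ acts trivially. ∎

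For connected $\Sigma$ containing an $A_4$, let $\delta(\Sigma)$ be the least dimension of a nonabelian module. By (c), a nonabelian module of that dimension is irreducible. By (b), $\delta$ does not decrease when $\Sigma$ is enlarged.

**Lemma 2.2.** *Suppose $\Sigma=A_\ell\times Y$ with $\ell\ge3$ and $Y$ connected, or $\Sigma=I_2^m$. Then all unordered pairs of far generators are conjugate.*

*Proof.* In the first case, take far vertices $(p,y)$ and $(p',y')$ with $1\le p\le p'\le\ell$. Decrease $p$ or increase $p'$ by one. The pair stays far: either the first components now differ by at least two, or they were equal before and $y,y'$ are far. So we can slide to $p=1$, $p'=\ell$. After that, $y$ and $y'$ slide freely.

In the second case, a far pair $B,C$ slides to $\{p\},\{q\}$ with $p\in B\setminus C$ and $q\in C\setminus B$. For $r\ne p,q$, we can then slide $\{p\}$ through $\{p,r\}$ to $\{r\}$. ∎

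**Lemma 2.3.** *Let $T,T'\subset\Gamma$ be connected, each containing an $A_4$, with every vertex of $T$ far from every vertex of $T'$. On a $G(\Gamma)$-module $V$ with $\dim V<\delta(T)\delta(T')$,*
$$(x_i-x_j)(x_k-x_l)=0\qquad(i,j\in T,\ \ k,l\in T').$$

*Proof.* Work in the image of $\mathbb C[G(T)\times G(T')]$ in $\operatorname{End}V$. Let $J$ and $J'$ be the ideals generated by the augmentation ideals of $G(T)'$ and $G(T')'$. These normal subgroups are perfect and commute with each other. Hence $J^2=J$, $J'^2=J'$ and $JJ'=J'J$, so $JJ'$ is idempotent.

Each composition factor of $V$ under $G(T)\times G(T')$ is a tensor product of two irreducible modules. By the dimension bound, one of the two is one-dimensional. So $JJ'$ kills every composition factor and is nilpotent. Therefore $JJ'=0$.

Finally, $x_i-x_j=(x_ix_j^{-1}-1)x_j\in J$, because $t_i$ and $t_j$ are conjugate in $G(T)$. Likewise $x_k-x_l\in J'$. ∎

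## 3. Local modules

Call a module *local*, with scalar $z$, if the operators $N_i=x_i-z$ satisfy
$$N_iN_j=0\quad\text{for all far }i,j.$$
The $x_i$ are invertible, so $z\neq0$ as soon as there is a far pair.

We will use four graphs $P$, each with an induced path $a=a_1,\dots,a_r=a'$, where $r\ge4$.

| Type | $P$ | Path from $a$ to $a'$ |
|---|---|---|
| (i) | $A_\ell$, $\ell\ge4$ | $P$ itself, in either direction |
| (ii) | $I_3^2$ | $(3,1),(2,1),(1,1),(1,2),(1,3)$ |
| (iii) | $P_9=\{\emptyset,1,2\}\times\{3,4,34\}\subset I_2^4$ | $13,\ 3,\ 234,\ 24$ |
| (iv) | $I_2^4$ | $13,\ 3,\ 234,\ 24$ |

Note that $P_9$ is a product $A_3\times A_3$. Let $F$ and $F'$ be the sets of vertices of $P$ far from $a$ and from $a'$. By inspection both are connected. Their union is $P$, except in type (iv), where it misses exactly $\emptyset$ and $1234$.

**Lemma 3.1.** *Let $\Sigma=P\times Y$, with $P$ from the table and $Y$ connected. In type (iv) assume $Y=I_2^{m-4}$. Let $V$ be an irreducible $G(\Sigma)$-module with $\dim V>1$. Suppose that*
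$$(x_{(a,y_0)}-z)(x_c-x_{c'})=0$$
*for some $z\in\mathbb C$, some $y_0\in Y$ and some edge $\{c,c'\}$ of $F\times Y$. Then $V$ is local with scalar $z$.*

*Proof.* Identify $P$ with $P\times\{y_0\}$. The group $G(F\times Y)$ preserves $\operatorname{Im}N_a$, and $x_c=x_{c'}$ on this subspace. By Lemma 2.1(b) all its generators agree there. So $\Theta=N_aN_v$ is independent of $v\in F\times Y$.

In particular $N_a(x_{a_3}-x_{a_4})=0$. The half twist in the braid group of the path reverses the order of its generators. Conjugating by it gives $N_{a'}(x_{a_{r-2}}-x_{a_{r-3}})=0$. By the same argument as before, $N_{a'}N_v=N_{a'}N_a=\Theta$ for all $v\in F'\times Y$. Hence $\Theta$ commutes with $x_v$ for all $v\in(F\cup F')\times Y$.

In type (iv) it remains to treat $v=(1234,y)$ and $v=(\emptyset,y)$. Put $j=(123,y)$ and $u=x_jx_vx_j^{-1}$ in the first case, and $j=(3,y)$ and $u=x_j^{-1}x_vx_j$ in the second. Each of $(13,y_0)$ and $(23,y_0)$ is either far from both $j$ and $v$, or forms a triangle with them having middle vertex $j$. By (2), $u$ commutes with $\Theta=N_{13}N_{23}$. So does $x_j$, since $j\in F'\times Y$. Hence so does $x_v$.

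By Schur's lemma $\Theta$ is a scalar. If $\Theta\ne0$, then $N_a$ is invertible, so $x_c=x_{c'}$ and $V$ is abelian, a contradiction. Thus $\Theta=0$, and Lemma 2.2 finishes the proof. ∎

**Lemma 3.2.** *Let $V$ be a nonabelian local module for a connected graph $A_\ell\times Y$, with $\ell\ge2$. The rank $s$ of $N_iN_j$ is the same for all adjacent $i,j$. Moreover $s\ge1$ and*
$$\dim V\ge s(\ell-1)|Y|.$$

*Proof.* The first claim follows from Lemma 2.1(a). If $s=0$, the module is abelian.

Consider the block matrix with entries $N_{(p,y)}N_{(p'+1,y')}$, whose rows $(p,y)$ and columns $(p',y')$ range over $\{1,\dots,\ell-1\}\times Y$. It factors through $V$, so its rank is at most $\dim V$.

Its entries vanish for $p'>p$. For $p'=p$ and $y\neq y'$, an entry vanishes unless $y,y'$ are joined by an arrow in the same direction as the arrow joining $p,p+1$. Since $Y$ has no oriented cycles, the matrix is block triangular in a suitable order. Each diagonal block has rank $s$. ∎

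**Lemma 3.3.** *Let $S$ be connected and contain an $A_4$. Let $V$ be a $G(S)$-module with at most one composition factor of dimension greater than one, counted with multiplicity. If $x\in\operatorname{End}V$ commutes with $G(S)$, then for some $z\in\mathbb C$,*
$$(x-z)(x_c-x_{c'})=0\qquad(c,c'\in S).$$

*Proof.* If there is no such factor, then $V$ is abelian and any $z$ works. Otherwise the factor occurs in the generalized eigenspace of some eigenvalue $z$ of $x$. Each quotient $\ker(x-z)^{k+1}/\ker(x-z)^k$ embeds in $\ker(x-z)$, so the factor occurs in $\ker(x-z)$. Thus $\operatorname{Im}(x-z)\cong V/\ker(x-z)$ has only one-dimensional factors. By Lemma 2.1, all generators agree on it. ∎

**Lemma 3.4.** *We have $\delta(A_\ell)\ge\ell-1$ for $\ell\ge4$, and $\delta(P_9)\ge6$.*

*Proof.* Let $V$ be a nonabelian $G(A_\ell)$-module of least dimension. Then $x_1$ is not scalar. Its commutant contains the noncommuting operators $x_3,x_4$, so some eigenspace $\ker(x_1-z)$ has dimension at least two. Hence $\dim V\ge3$, which settles $\ell=4$.

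If $\ell=5$ and $\dim V=3$, then $\operatorname{Im}(x_1-z)$ is a line, and $x_3=x_4$ on it. Lemmas 3.1 and 3.2 give $\dim V\ge4$, a contradiction.

If $\ell\ge6$ and $\dim V<\ell-1$, then $\dim V<2\delta(A_{\ell-2})$ by induction. Apply Lemma 3.3 with $x=x_a$ and $S=F$. Lemmas 3.1 and 3.2 then give $\dim V\ge\ell-1$, a contradiction.

For $P_9$, the set $F$ contains the path $14,4,234,23$, so $2\delta(F)\ge6$. The same three lemmas give $\delta(P_9)\ge(3-1)\cdot3=6$. ∎

## 4. Small local modules are reflection representations

In this section $V$ is an irreducible local $G(\Gamma)$-module with $\dim V>1$. After twisting by a character we may assume $z=1$.

Put $W_i=\operatorname{Im}N_i$. If $i,j$ are far, then $x_j$ fixes $W_i$ pointwise. If they are adjacent, then $x_ix_jW_i=W_j$, and the braid relation reads
$$N_i+N_i^2+N_iN_jN_i=N_j+N_j^2+N_jN_iN_j.$$
Both sides have image in $W_i\cap W_j$. Therefore, for adjacent $i,j$,
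$$W_i\cap W_j=0\quad\Longrightarrow\quad x_iN_i=-N_iN_jN_i.\tag{3}$$

**Lemma 4.1.** *If $m\ge m_0$ and $\dim V<e^m$, then each $W_i$ is a line, and $W_i\ne W_j$ for adjacent $i,j$.*

*Proof.* Choose a vertex $o$ with three mutually far neighbours $p_1,p_2,p_3$, as follows.

- For $d\ge4$, take $o=(2,2)$ and neighbours $(1,1),(2,3),(3,2)$, with all further coordinates equal to $1$.
- For $d=3$, take $o=\emptyset$ and neighbours $\{1\},\{2\},\{3,\dots,m\}$.

Put $K_r=W_o\cap W_{p_r}$. For $r\ne r'$, the operator $x_{p_{r'}}$ fixes $K_r$ pointwise, so
$$x_oK_r=x_ox_{p_{r'}}K_r\subset W_o\cap W_{p_{r'}}=K_{r'}.$$
These six inclusions force $K_1=K_2=K_3=:K$ and $x_oK=K$. Each $x_{p_r}$ is the identity on $K$. By the braid relation, so is $x_o$. So is $x_v$ whenever $v$ is far from some $p_r$.

This accounts for every vertex, except the top vertex $\top=\{1,\dots,m\}$ when $d=3$. In that case put $u=x_{12}x_\top x_{12}^{-1}$. Both $u$ and $x_3$ commute with $x_1$, and they satisfy the braid relation with each other. So the pair $(x_1,u)$ is conjugate to $(x_1,x_3)$, and $(u-1)N_1=0$. Hence $u$, and therefore $x_\top$, is the identity on $K$.

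Thus $G(\Gamma)$ fixes $K$, and $K=0$. By Lemma 2.1(a), $W_i\cap W_j=0$ for every edge. Since $2(e-1)e^{m-1}\ge e^m$, Lemma 3.2 gives $s=1$. Now (3) gives $\operatorname{rank}N_i=1$. ∎

**Lemma 4.2.** *Suppose each $W_i$ is a line and $W_i\ne W_j$ for adjacent $i,j$. Write $\lambda=\det x_i=(-1)^m\zeta$, and assume $m\ge m_0$ or $\lambda=1$. Then $\lambda$ determines $V$ up to isomorphism, and*
$$\dim V=\begin{cases}b_m&\text{if }\zeta=1,\\ b_m+(-1)^m&\text{if }\zeta^d=1,\ \zeta\ne1,\\ e^m&\text{if }\zeta^d\ne1.\end{cases}$$

*Proof.* Write $N_i=v_i\otimes f_i$ with $v_i\in V$ and $f_i\in V^*$, and put $M_{ij}=f_i(v_j)$. Then $M_{ii}=\lambda-1$, and $M_{ij}=0$ for far $i,j$. By (3), $M_{ij}M_{ji}=-\lambda$ for adjacent $i,j$.

*Triangles.* We claim that for each triangle $i\to j\to k$, $i\to k$,
$$M_{ij}M_{jk}M_{ki}=\lambda.\tag{4}$$
This equation is cyclically symmetric, and is equivalent to $f_k(x_iv_j)=0$.

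Suppose it fails. For each cyclic rotation of $(i,j,k)$, the rank one operators $N_k$ and $x_iN_jx_i^{-1}$ commute by (2) and have nonzero product. So they are proportional and have nonzero trace. Both traces are $\lambda-1$. Hence $\lambda\neq1$ and $x_k=x_ix_jx_i^{-1}$.

It now suffices to find a rotation and a neighbour $l$ of $k$ such that $t_l$ commutes with $t_it_jt_i^{-1}$. Then $x_l$ commutes with $x_k$, so $V$ is abelian by Lemma 2.1(b), a contradiction.

If $d=3$, extend the triangle to a chain of four subsets by adding a vertex $l$. Choose the rotation so that $l$ is not cyclically between $i$ and $j$, and apply (2) to $(i,j,l)$.

If $d\ge4$, the first coordinate takes at most two values on the triangle, so it omits $e$ or omits $1$. If it omits $e$, let $k$ be the smallest of the triangle's vertices with maximal first coordinate, and put $l=k+(1,0,\dots,0)$. Then $l$ is far from the other two vertices. The other case is symmetric. This proves (4).

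*Normal form.* Put $\alpha_{ij}=-M_{ij}$ for arrows $i\to j$. Equation (4) says that $\alpha_{ij}\alpha_{jk}=\alpha_{ik}$ on triangles. In particular the two ways around a unit square give the same product. So the product $\gamma_i$ of the $\alpha$'s along a monotone lattice path from $(1,\dots,1)$ to $i$ is independent of the path, and $\alpha_{ij}=\gamma_j/\gamma_i$ for every arrow.

Replace $(v_i,f_i)$ by $(v_i/\gamma_i,\gamma_if_i)$. Then $M_{ij}=-1$ and $M_{ji}=\lambda$ for all $i\to j$. That is,
$$M=\lambda L^{\mathsf T}-L,\qquad L=(1+E)^{\otimes m},$$
where $E$ is the $e\times e$ upper shift matrix.

By irreducibility, the $v_i$ span $V$ and the $f_i$ have no common kernel. Hence $V\cong\mathbb C^\Gamma/\ker M$, with action $x_iv_j=v_j+M_{ij}v_i$. So $\lambda$ determines $V$.

*Dimension.* The tridiagonal determinant recursion gives
$$\det\big(\lambda(1+E)^{\mathsf T}-(1+E)\big)=\frac{\lambda^d-(-1)^d}{\lambda+1}.$$
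Its roots are the $e$ distinct numbers $-\omega$ with $\omega^d=1$ and $\omega\ne1$. Therefore $(L^{\mathsf T})^{-1}L$ is diagonalizable, and $\dim\ker M$ is the number of $m$-tuples of such $\omega$ with product $\zeta$.

This number is $0$ if $\zeta^d\ne1$. Otherwise, by orthogonality of characters, it is $(e^m+(-1)^me)/d$ for $\zeta=1$ and $(e^m-(-1)^m)/d$ for $\zeta\ne1$. Subtracting from $e^m$ gives the result. ∎

## 5. Small irreducible modules are local

**Theorem 5.1.** *Let $m\ge m_0$, and let $V$ be an irreducible $G(\Gamma)$-module with $1<\dim V\le b_m+1$. There are $z\in\mathbb C^*$ and a $d$-th root of unity $\zeta$ such that*
$$\operatorname{rank}(x_i-z)=1,\qquad\det(z^{-1}x_i)=(-1)^m\zeta.$$
*The pair $(z,\zeta)$ determines $V$. Its dimension is $b_m$ if $\zeta=1$, and $b_m+(-1)^m$ otherwise.*

*In particular $\delta(\Gamma)\ge b_m-1$, and $\delta(\Gamma)\ge b_m$ for even $m$.*

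*Proof.* By (1), $b_m+1<e^m$. So by §4 it suffices to prove that $V$ is local. We use induction on $d+m$.

Choose a vertex $w_0$ and a subgraph $S_0$ of $I_e^{m_0}$, and a number $\kappa_0$, from this table.

| $d$ | $w_0$ | $S_0$ | $\kappa_0$ | $b_{m_0}$ |
|---|---|---|---|---|
| $3$ | $12$ | $P_9$ | $6$ | $10$ |
| $4$ | $(1,1)$ | the path $(3,1),(3,2),(3,3),(2,3),(1,3)$ | $4$ | $6$ |
| $5$ | $(4,1)$ | the path $(2,1),(1,1),(1,2),(1,3),(2,4),(3,4),(4,4),(4,3)$ | $7$ | $12$ |
| $\ge6$ | $(e,1)$ | $\{i_1\le e-1,\ i_2\ge2\}\cong I_{e-1}^2$ | $(e-1)(e-2)$ | $e(e-1)$ |

Embed $I_e^{m_0}$ in $\Gamma$ by setting the remaining coordinates equal to $1$. For $d=3$ this is the usual inclusion of subsets. Let $w$ be the image of $w_0$, and put
$$S=S_0\times I_e^{m-m_0},\qquad \kappa=\kappa_0e^{m-m_0}.$$

Every vertex of $S$ is far from $w$. The graph $S$ has the form $P\times Y$ of Lemma 3.1, of type (iii) for $d=3$ and of type (i) otherwise. By Lemma 3.2, a nonabelian local $G(S)$-module has dimension at least $\kappa$. Also
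$$2\kappa\ge b_m+2.\tag{5}$$
For $m=m_0$ this is read from the table, and it passes from $m-1$ to $m$ by (1).

**Claim.** *Every $G(S)$-composition factor $R$ of $V$ with $\dim R>1$ has $\dim R\ge\kappa$.*

For $m=m_0$ and $d\le5$, this is Lemma 3.4. For $m=2$ and $d\ge6$, it is the induction hypothesis in degree $d-1$.

Suppose $m>m_0$. We choose $T,T'$ as in Lemma 2.3, with $\delta(T)\delta(T')>b_m+1$.

- *Case $d\ge4$.* Take $T=\{i_m=1\}$ and $T'=\{i_m=e\}$. Put $\beta=b_{m-1}\ge e(e-1)\ge2e$. By induction and (1),
$$\delta(T)\delta(T')\ge(\beta-1)^2>e(\beta+1)+1\ge b_m+1.$$
- *Case $d=3$, $m=5$.* Take the paths
$$T=(12,123,13,134,14,145,15),\qquad T'=(234,24,245,25,235,35,345).$$
By Lemma 3.4, $\delta(T)\delta(T')\ge36>23=b_5+1$.
- *Case $d=3$, $m\ge6$.* Take $T=\{B:1\in B,\ 4\notin B\}$ and $T'=\{B:4\in B,\ 1\notin B\}$. Both are copies of $I_2^{m-2}$. Put $\beta=b_{m-2}\ge10$. By induction and (1),
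$$\delta(T)\delta(T')\ge(\beta-1)^2>4\beta+3\ge b_m+1.$$

In each case $T$ contains $w$ and a vertex $v=(a,y_0)$ of $S=P\times Y$, while $T'$ contains an edge $\{c,c'\}$ of $F\times Y$. For $d\ge4$ this holds because the last coordinate is unrestricted in $S$. For $d=3$, take $v=13$ and $\{c,c'\}=\{24,234\}$. Lemma 2.3 gives
$$(x_v-x_w)(x_c-x_{c'})=0.$$

Since $x_w$ commutes with $G(S)$, we may realize $R$ as a composition factor for $G(S)\times\langle t_w\rangle$. On this factor $x_w$ acts by a scalar. Lemma 3.1 now shows that $R$ is local, so $\dim R\ge\kappa$. This proves the claim.

By the claim and (5), $V$ has at most one $G(S)$-composition factor of dimension greater than one. Lemma 3.3 gives $z$ with
$$(x_w-z)(x_c-x_{c'})=0\qquad(c,c'\in S).$$
We now apply Lemma 3.1 to $\Gamma$ itself.

- For $d\ge5$, use type (i) with $P=I_e$, $a=e$, and the edge $\{(1,2),(1,3)\}$.
- For $d=4$, use type (ii) and the edge $\{(1,3),(2,3)\}$, after sliding $w$ through $(2,1)$ to $(3,1)$.
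- For $d=3$, use type (iv) and the edge $\{4,24\}$, after sliding $w=12$ through $1$ to $13$.

In every case $V$ is local. ∎

## 6. Proof of Theorem C

We use two standard inputs.

**Lefschetz theory** [V1, Chapters 2–3]. The vanishing cycles generate $H_{\mathbb Z}$ and form one orbit up to sign. A meridian acts by $x\mapsto x\pm Q(x,\nu)\nu$, where $\nu$ is its vanishing cycle, with determinant $(-1)^m$. The representation $H_1$ is irreducible. The index of $H_{\mathbb Z}$ in its dual lattice is $1$ for odd $n$, and at most $d$ for even $n$.

**Cyclic covers** [CT]. For $\zeta\ne1$, a meridian acts on $H_\zeta$ by an operator $x$ with $\operatorname{rank}(x-1)\le1$ and $\det x=(-1)^m\zeta$. This fixes our labelling of the eigenspaces.

The kernel of $\widetilde\Pi\to\Pi$ is generated by the central loop $\tau:\theta\mapsto\exp(2\pi i\theta)f$. This loop acts on the cyclic cover by a generating deck transformation, so it acts on $H_\zeta$ by the scalar $\zeta^{\pm1}$.

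The discriminant is irreducible of degree $D=(m+1)e^m$. So the abelianization of $\widetilde\Pi$ is $\mathbb Z$, with meridians mapping to $1$ and $\tau$ to $D$. The abelianization of $\Pi$ is $\mathbb Z/D$.

*Proof of (1).* Lift Lönne's generators to meridians in $\widetilde\Pi$. The relations of $G(\Gamma)$ are homogeneous and $\widetilde\Pi\to\Pi\times\mathbb Z$ is injective, so the lifts satisfy these relations. The subgroup they generate surjects onto $\Pi$, so it contains $\widetilde\Pi'$. It also surjects onto the abelianization. Thus $G(\Gamma)$ surjects onto $\widetilde\Pi$.

By Theorem 5.1, it remains to check that $H_\zeta$ is irreducible with parameters $(1,\zeta)$. We know this for $\zeta=1$.

Let $\zeta\neq1$. If $H_\zeta$ were abelian, the image of $\widetilde\Pi$ would be generated by one meridian and would fix a hyperplane pointwise. But $\tau$ fixes no nonzero vector. So $H_\zeta$ has a composition factor $R$ with $\dim R>1$.

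Since $\operatorname{rank}(x-1)\le1$, meridians act trivially on all the other composition factors. Hence $R$ has parameters $(1,\zeta)$. Theorem 5.1 gives $\dim R=\dim H_\zeta$, so $H_\zeta=R$. ∎

**Lemma 6.1.** *Let $m\ge m_0$. A representation $V$ of $\Pi$ over $\mathbb Q$ with $\dim V\le b$ either has finite cyclic image or is isomorphic to $\epsilon\otimes H_{\mathbb Q}$ for a character $\epsilon:\Pi\to\{\pm1\}$.*

*Proof.* An abelian image is finite cyclic. Otherwise, by Lemma 2.1(c), $V_{\mathbb C}$ has a composition factor $R$ of dimension $r>1$, with parameters $(z,\zeta)$. Since $r\ge b-1\ge5$, it is the only such factor. So its isomorphism class is invariant under $\operatorname{Aut}(\mathbb C)$.

The characteristic polynomial $(X-z)^{r-1}(X-(-1)^mz\zeta)$ of a meridian on $R$ is therefore rational. Hence $z,\zeta\in\mathbb Q$. As $\det R$ has finite order, $z=\pm1$ and $\zeta=\pm1$.

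Suppose $\zeta=-1$. Then $b+(-1)^m\le b$, so $m$ is odd and $D$ is even. Thus $\tau$ acts on $R$ by $-z^D=-1$. This is impossible, because $\tau$ is trivial in $\Pi$.

So $\zeta=1$ and $V_{\mathbb C}=R\cong\epsilon\otimes H_1$. Representations over $\mathbb Q$ that are isomorphic over $\mathbb C$ are isomorphic over $\mathbb Q$. ∎

**Lemma 6.2.** *Let $(d,n)\ne(3,2)$, and let $\rho$ be the monodromy of $\mathbb H$. Suppose $\varphi\in\mathrm{GL}(H_{\mathbb Q})$ conjugates $\epsilon\otimes\rho$ to a homomorphism $\Pi\to O$. Then a rational multiple of $\varphi$ lies in $\mathrm{GL}(H_{\mathbb Z})$ and preserves $Q$ up to sign.*

*Proof.* The lattice $\Lambda=\varphi^{-1}H_{\mathbb Z}$ is $\rho$-invariant. So the nonzero cyclic group $Q(\Lambda,\nu)\subset\mathbb Q$ is the same for all vanishing cycles $\nu$. Rescale $\varphi$ so that this group is $\mathbb Z$. The Picard–Lefschetz formula gives $\nu\in\Lambda$, so
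$$H_{\mathbb Z}\subset\Lambda\subset H_{\mathbb Z}^*.$$

By Schur's lemma, $\varphi^*Q=cQ$ with $c\in\mathbb Q^*$. Since $(\Lambda,cQ)\cong(H_{\mathbb Z},Q)$, comparing discriminants gives $|c|^b=[\Lambda:H_{\mathbb Z}]^2$. In particular $c$ is an integer.

For odd $n$ the index is $1$. For even $n$ we have $|c|^b\le d^2<2^b$. In both cases $|c|=1$ and $\Lambda=H_{\mathbb Z}$. ∎

Lemmas 6.1 and 6.2 prove Theorem C(2). Since $\Pi$ surjects onto $\pi_1^{\rm orb}(\mathcal M)$, the conclusion also holds for that group.

## 7. Proofs of Theorem A and the corollaries

We use Schmid's theorem of the fixed part [S, Theorem 7.22]. For a polarized integral variation of Hodge structure on a smooth quasiprojective variety, the global flat sections carry a Hodge structure, and evaluation at each point is a morphism of Hodge structures. Applied on a finite cover, it shows that a variation with finite monodromy has constant period map.

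*Proof of Theorem A(1).* The monodromy of $\mathbb V$ is infinite. We first show that its fibre satisfies $V_{\mathbb Q}\cong\epsilon\otimes H_{\mathbb Q}$ as a representation. For $m\ge m_0$ this is Lemma 6.1.

The remaining case is plane cubics, where $b=2$. A polarization of even weight and rank at most two is definite, so here the monodromy must lie in $\mathrm{SL}_2(\mathbb Z)$. It is nonabelian, since $\Pi$ has finite abelianization. So adjacent $x_i,x_j$ do not commute.

The $x_i$ have infinite order. Otherwise they would have order at most three in $\mathrm{PSL}_2(\mathbb Z)$. The quotients of $B_3$ by the square or the cube of a generator are finite, so two adjacent generators would generate a finite subgroup of $\mathrm{SL}_2(\mathbb Z)$. Such subgroups are cyclic, a contradiction.

Local monodromy is quasi-unipotent [S, Lemma 4.5]. So after a sign twist the $x_i$ are nontrivial unipotent matrices. Two such $2\times2$ matrices commute exactly when $W_i=W_j$, and then $N_iN_j=0$. Thus the module is irreducible and local, and Lemma 4.2 applies with $\lambda=1$. It applies to $H_1$ for the same reasons, so the two are isomorphic.

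In all cases, then, Schur's lemma shows that the flat sections of $\operatorname{Hom}(\epsilon\otimes\mathbb H_{\mathbb Q},\mathbb V_{\mathbb Q})$ form a line, spanned by an isomorphism $\varphi$. By the theorem of the fixed part, this line is a rational Hodge structure of rank one. It therefore has type $(k,k)$ for some $k$. Up to a Tate twist, $\varphi$ is an isomorphism of Hodge structures at every point. ∎

*Proof of Theorem A(2).* A nonconstant horizontal holomorphic map $\Psi:U\to O\backslash\mathcal D$ defines a polarized integral variation with the same lattice and weight as $\mathbb H$. By (1), there is $\varphi\in\mathrm{GL}(H_{\mathbb Q})$ that carries the lift of $\Phi$ to the lift of $\Psi$ and intertwines the monodromies up to sign.

By Lemma 6.2, we may assume that $\varphi\in\mathrm{GL}(H_{\mathbb Z})$ and $\varphi^*Q=\pm Q$. Both $Q$ and $\varphi^*Q$ polarize $\mathbb H$, so the sign is positive. Hence $\varphi\in O$ and $\Psi=\Phi$. ∎

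*Proof of Corollary B.* The map $\Psi$ defines a polarized variation of rank $2h\le 2g=b$. Theorem A(1) gives $h=g$. In these cases $O\backslash\mathcal D=\mathcal A_g$, so Theorem A(2) applies. ∎

*Proof of Corollary D.* Let $f:\mathcal M\to\mathcal M$ be nonconstant and holomorphic. By the local Torelli theorem [G], $\Phi$ has discrete fibres on $\mathcal M$. So $\Phi\circ f$ is nonconstant. It is also horizontal, so $\Phi\circ f=\Phi$ by Theorem A. By generic Torelli, $f$ fixes a dense set of points. Hence $f$ is the identity. ∎

**Remark.** Theorem A(1) is false on $\widetilde U$ when $d$ and $n$ are both even, because the double cover gives a variation of rank $b-1$. For quartic surfaces it corresponds to the ten-dimensional intermediate Jacobian of the quartic double solid. The sign computation in Lemma 6.1 shows that it does not descend to $U$.
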